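\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bproof}{\noindent Proof - }
\newcommand{\eproof}{\ $\Box$ \vskip .1in}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tPhi}{\tilde\Phi}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hamiltonian actions of complexity two with isolated\\
fixed points are hard Lefschetz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Karshon asked whether a compact symplectic manifold which has a Hamiltonian
circle action with isolated fixed points must have the hard Lefschetz property.
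We show that it does, and that it satisfies the Hodge--Riemann relations, if it
also has a Hamiltonian action of complexity at most two of some compact connected
group. The dimension is arbitrary and the group need not be abelian. The proof
takes the manifold apart by equivariant symplectic surgery.
\end{abstract}

{\footnotesize \tableofcontents}

\section{Introduction}

In 2005 Y. Karshon \cite[Problem 4.2]{BIRS} asked whether a compact symplectic
manifold $(M^{2n},\omega)$ which has a Hamiltonian circle action with isolated
fixed points is hard Lefschetz. This means that the maps
$$ [\omega]^{n-k}: H^k(M,\R) \to H^{2n-k}(M,\R) $$
are isomorphisms. S. Tolman \cite[Problem 4.3]{BIRS} asked the weaker question
of whether the even Betti numbers increase up to the middle dimension. One
cannot simply choose an invariant K\"ahler structure and apply Hodge theory,
since by the examples of Tolman \cite{T} and Woodward \cite{W1} there may be
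none, even for a torus of dimension $n-1$.

The published answers that we know are confined to low dimensions or to special
actions. Hard Lefschetz holds for toric manifolds \cite{D}, in dimension four
\cite{Ka}, for semifree actions \cite{TW}, and for certain GKM actions, notably
in dimension six \cite{CK2,Lu}. Tolman's question has been answered in dimension
eight by Cho and Kim \cite{CK1}, for index-increasing moment maps by Cho
\cite{C2}, and very recently in dimension ten by Cho \cite{C3}.

The purpose of this note is to answer both questions, in every dimension, when
$M$ has a Hamiltonian action of complexity at most two. The complexity of an
action of a compact connected group $K$ is half the dimension of a generic
reduced space. Thus the result applies to effective actions of $T^{n-1}$ and
$T^{n-2}$, and in particular to every Hamiltonian GKM manifold of dimension at
most eight. It also applies to any action of $K$ which is locally free at some
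point and satisfies
$$ \dim M \le \dim K + {\rm rank}\, K + 4. $$
We do not settle the questions in complexity three or more.

The method comes from Woodward's paper \cite{W1}. He cuts a flag variety along a
function of the eigenvalues of the moment map. Such a function generates a
circle action only on an open set, and the cut destroys the K\"ahler structure.
We use the same cuts to take an arbitrary action apart. The final pieces are
bundles with small K\"ahler fibers, and the Hodge--Riemann relations, unlike the
K\"ahler condition, survive when the pieces are glued back together. Complexity
two is the last case in which these relations are a topological condition on the
reduced spaces, namely $b^+=1$.

Several other ideas are borrowed. The linear algebra of the gluing step is the
simplest case of an argument of Saito \cite{Sa} and Guill\'en--Navarro Aznar
\cite{GN} for degenerations of K\"ahler manifolds. Proving the Hodge--Riemann
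relations by surgery and rescaling goes back to McMullen \cite{Mc}. Cutting by a
polytope is due to Woodward \cite{W2} and Meinrenken \cite{M}, and we remove
singularities as in Kirwan \cite{Ki2} and Meinrenken--Sjamaar \cite{MS}. The
condition $b^+=1$ was used in complexity two by Lin \cite{Li}, in his work on
log-concavity.

\section{The Hodge--Riemann relations}

Cutting produces orbifolds, so we work with them from the start. Symplectic
orbifolds are compact unless we say otherwise, and may be disconnected or empty.
A suborbifold considered as a space in its own right is given its effective
structure. Cohomology has real coefficients. We fix a compact connected group
$K$ with maximal torus $T$, and write $\Phi$ for the moment map of $K$.

We use the standard theory of Hamiltonian orbifolds \cite{Ki1,LT,LMTW,MS}: the
equivariant normal forms near an orbit and near a symplectic or coisotropic
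suborbifold, the cross-section theorem, and the convexity and connectedness
theorems. We also use two facts from Morse theory. The moment map of a circle
action is a perfect Morse--Bott function with even indices, so that restriction
of cohomology to its minimum is onto. For a Hamiltonian action of a connected
group, equivariant cohomology maps onto ordinary cohomology.

A {\em Lefschetz module} of weight $n$ is a finite-dimensional graded real vector
space $V=V^0\oplus\dots\oplus V^n$, with a non-degenerate symmetric form pairing
$V^k$ with $V^{n-k}$ and a self-adjoint operator $\ell$ of degree one. For
$2k\le n$, a vector $v\in V^k$ is {\em primitive} if $\ell^{n-2k+1}v=0$. We call
$V$ {\em positive} if
$$ (-1)^k (v,\ell^{n-2k}v)>0 $$
for all non-zero primitive $v\in V^k$. In this case
$\ell^{n-2k}:V^k\to V^{n-k}$ is injective, hence bijective. Positivity is an open
condition on $\ell$ and the form. It is preserved by orthogonal sums, by tensor
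products, and by taking invariants under a finite group of automorphisms.

\begin{defn}
{\rm For a symplectic orbifold $N$, let $A(N)=\bigoplus_k H^{2k}(N)$, with the
intersection form and with $\ell$ given by the symplectic class. We say that $N$
is {\em HR} if this module is positive for each component of $N$.}
\end{defn}

Points and surfaces are HR. A connected four-dimensional orbifold is HR if and
only if $b^+=1$. A K\"ahler orbifold whose cohomology is of type $(p,p)$ is HR,
by Hodge theory \cite{B}.

Now let $N$ be a connected Hamiltonian $K$-orbifold. The symplectic slice at
$m\in N$ is $V_m=(\fk m)^\omega/((\fk m)^\omega\cap\fk m)$, and
$$ \dim V_m=\dim N-\dim K+2\dim K_m-\dim K_{\Phi(m)}. $$
This number is constant on the dense open set where both stabilizers have minimal
dimension. Half of its value there is the {\em complexity} $c(N)$.

\begin{defn}
{\rm A Hamiltonian $K$-orbifold $N$ is {\em admissible} if its components have
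complexity at most two, and every four-dimensional component of $N^T$ has
$b^+=1$.}
\end{defn}

\begin{thm}\label{main}
Every admissible Hamiltonian $K$-orbifold is HR.
\end{thm}

The proof occupies the rest of this section and the next two.

\subsection{Complexity computations}

\begin{lemma}\label{cx}
Let $N$ be a connected Hamiltonian $K$-orbifold. Then
\begin{enumerate}
\item[(1)] $\dim V_m^{\fk_m}\le 2c(N)$ for every $m\in N$.
\item[(2)] A connected invariant symplectic suborbifold has complexity at most
$c(N)$.
\item[(3)] The components of $N^T$ have dimension at most $2c(N)$.
\end{enumerate}
\end{lemma}

\bproof By the normal form, a neighborhood of $Km$ is finitely covered by an open
subset of the product of a Hamiltonian $K$-space with $V_m^{\fk_m}$, where $K$
acts trivially on the second factor. So $V_m^{\fk_m}$ is a summand of the slice
at every nearby point, which gives (1).

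At a generic point $m$ of a suborbifold as in (2), the slice of the suborbifold
is fixed by $\fk_m$ and embeds in $V_m$. So (2) follows from (1).

Let $F$ be a component of $N^T$, and choose $m\in F$ with $\dim K_m$ minimal.
Only finitely many subalgebras of $\fk$ contain $\ft$, so the stabilizer algebra
is constant on a neighborhood of $m$ in $F$. Hence $\fk_m$ fixes $T_mF$. Since
$\fk/\fk_m$ has no $T$-invariants, $T_mF=(T_mN)^T$ is isomorphic to $V_m^T$, and
it lies in $V_m^{\fk_m}$. This proves (3).
\eproof

It follows that an invariant symplectic suborbifold of an admissible orbifold is
admissible. Indeed, by (3) a four-dimensional component of its fixed set is a
component of $N^T$.

\subsection{Bundles with small fibers}

Let $G$ be a compact Lie group with identity component $G^0$, and let
$\Gamma=G/G^0$. Suppose that $G$ acts locally freely on a compact orbifold $P$
and that $B=P/G$ is symplectic. Put $\tilde B=P/G^0$. Let $Q$ be a connected
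Hamiltonian $G$-orbifold with no odd cohomology.

On $E=(P\times Q)/G$ there are two natural classes: the pull-back $\beta$ of the
symplectic class of $B$, and the class $\varphi$ induced by the equivariant
symplectic class of $Q$. If the form on $Q$ is multiplied by $\eps$, the minimal
coupling form on $E$ has class $\beta+\eps\varphi$.

\begin{lemma}\label{thin}
If $(A(\tilde B)\otimes A(Q))^\Gamma$ is positive, then $A(E)$ with the operator
$\beta+\eps\varphi$ is positive for all small $\eps>0$. In particular this holds
if $G$ is connected and $B$ and $Q$ are HR.
\end{lemma}

\bproof Choose a graded $\Gamma$-equivariant linear section of
$H^*_{G^0}(Q)\to H^*(Q)$. By Leray--Hirsch it identifies $A(E)$ with
$(A(\tilde B)\otimes A(Q))^\Gamma$. Under this identification, the product of
$b\otimes q$ and $b'\otimes q'$ is $bb'\otimes qq'$ plus terms of lower degree in
the second factor.

Let $s_\eps$ act on $A(\tilde B)\otimes A^j(Q)$ by $\eps^j$, and let
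$\dim Q=2m$. As $\eps\to0$, the operator
$s_\eps^{-1}(\beta+\eps\varphi)s_\eps$ tends to $\ell\otimes1+1\otimes\ell$, and
the form $\eps^{-m}(s_\eps\,\cdot\,,s_\eps\,\cdot\,)$ tends to a positive
multiple of the product form. The lemma follows because positivity is an open
condition.
\eproof

\section{Surgery along a circle action}

\subsection{Gluing a cut back together}

We say that a continuous function $\mu:N\to\R$ is a {\em cutting function at $a$}
if, for some $\eta>0$, it is the moment map of a circle action on
$\mu^{-1}(a-\eta,\infty)$, and $a$ is a regular value. Lerman's construction
\cite{L} then gives symplectic orbifolds $N_{\le a}$ and $N_{\ge a}$. They are
obtained from $\mu^{-1}(-\infty,a]$ and $\mu^{-1}[a,\infty)$ by collapsing the
orbits in $\mu^{-1}(a)$. Each contains the reduced space
$N_a=\mu^{-1}(a)/S^1$ in codimension two, and the two normal bundles have
opposite Euler classes. The circle acts on all of $N_{\ge a}$. If $\mu$ is
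$K$-invariant, all three are Hamiltonian $K$-orbifolds.

For example, identify a neighborhood of a symplectic suborbifold with a disk
bundle in its normal bundle, carrying a minimal coupling form. The function
$r=|v|^2/2$ generates the rotation of the fibers. For small $\delta$, the
function $-r$, extended by a constant, is a cutting function at $-\delta$. The
piece $r\ge\delta$ is the {\em blow-up of size $\delta$}.

\begin{lemma}\label{glue}
Let $\mu$ be a cutting function at $a$ on a connected orbifold $N$. If
$N_{\le a}$, $N_{\ge a}$ and $N_a$ are HR, then so is $N$.
\end{lemma}

\bproof Let $\dim N=2n$ and $D=N_a$, and let $i_-$ and $i_+$ be the inclusions
of $D$ in $N_{\le a}$ and $N_{\ge a}$. Put
$$ V=A(N_{\le a})\oplus A(N_{\ge a}),\qquad f=i_+^*-i_-^*:V\to A(D),
\qquad U=\ker f. $$
The adjoint $g=(-i_{-*},i_{+*})$ of $f$ has degree one, and both maps commute
with $\ell$. The composition $fg$ is multiplication by the sum of the two Euler
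classes, so it is zero. Thus $U^\perp=gA(D)$ lies in $U$. We claim that there is
an isomorphism of Lefschetz modules
\begin{equation}\label{sub}
A(N)\cong U/gA(D).
\end{equation}

Let $p$ be the collapsing map from $N$ to $\bar N=N_{\le a}\cup_D N_{\ge a}$.
Since $D$ is the minimum of a moment map on each component of $N_{\ge a}$ which
meets it, $i_+^*$ is onto in all degrees. By Mayer--Vietoris, the even cohomology
of $\bar N$ is $U$. The mapping cylinder of $p$ and the Thom isomorphism give an
exact sequence
$$ H^j(\bar N)\stackrel{p^*}{\longrightarrow}H^j(N)\longrightarrow H^{j-1}(D), $$
in which the second map is restriction to $\mu^{-1}(a)$ followed by integration
over the circle. This map factors through the cohomology of
$N_{\ge a}\setminus D$, so by the Gysin sequence its image lies in the kernel of
$i_{+*}$. But $i_{+*}$ is adjoint to a surjection. Hence the second map vanishes
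and $p^*$ is onto.

Any element of $U$ is represented by a pair of closed forms which near $D$ are
pulled back from the same form on $D$. It follows that $p^*$ preserves the
intersection form, and so its kernel is the radical $gA(D)$ of $U$. Near
$\mu^{-1}(a)$ the form $\omega$ is the pull-back of the reduced form plus
$d((\mu-a)\theta)$, where $\theta$ is a connection, and $(\mu-a)\theta$ is smooth
on both cuts. Subtracting the differential of a cut-off multiple of this one-form
shows that $p^*$ takes the pair of symplectic classes to $[\omega]$. This proves
(\ref{sub}).

Now let $u\in U^k$, with $2k\le n$, represent a non-zero primitive class. Then
$\ell^{n-2k+1}u=g(b)$ for some $b\in A^{n-k}(D)$. Since $A(D)$ is positive of
weight $n-1$, we can write $b=\ell^{n-2k+1}b'$ with $b'\in A^{k-1}(D)$. The
vector $u'=u-g(b')$ represents the same class, and it is non-zero and primitive
in $V$. Therefore $(-1)^k(u',\ell^{n-2k}u')>0$.
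\eproof

Formula (\ref{sub}) does not use the HR hypotheses. In dimension four it gives
\begin{equation}\label{bplus}
b^+(N)=b^+(N_{\le a})+b^+(N_{\ge a})-b_0(N_a).
\end{equation}

\subsection{Cuts are admissible}

The following is a form of the signature formula of Jones and Rawnsley
\cite{JR}. We include a proof which applies to orbifolds.

\begin{lemma}\label{six}
Let $X$ be a connected six-dimensional orbifold with a non-trivial Hamiltonian
circle action, whose minimum $F_0$ has dimension four. If the maximum has
dimension less than four, or has $b^+=1$, then $b^+(F_0)=1$.
\end{lemma}

\bproof Let $2\nu_F$ be the index of a fixed component $F$. Remove tubular
neighborhoods of the fixed components and divide by the circle. The result is an
oriented five-dimensional orbifold. Its boundary components are weighted
projective bundles over the $F$, with orientations $(-1)^{\nu_F}$, and their
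signatures add up to zero. Hence $\sum(-1)^{\nu_F}\sigma(F)=0$, where a point has
signature one and a surface has signature zero.

Put $\tau(F)=\sum_k(-1)^kb_{2k}(F)$. By Morse theory and Poincar\'e duality,
$\sum(-1)^{\nu_F}\tau(F)=\tau(X)=0$. The difference $\sigma(F)-\tau(F)$ vanishes
for points and surfaces, and equals $2b^+(F)-2$ in dimension four. Only the
minimum and the maximum can have dimension four, and the lemma follows.
\eproof

\begin{lemma}\label{adm}
If $N$ is admissible and $\mu$ is a $K$-invariant cutting function at $a$, then
$N_{\le a}$, $N_{\ge a}$ and $N_a$ are admissible.
\end{lemma}

\bproof Since $N_a$ is an invariant symplectic suborbifold of $N_{\ge a}$, it is
enough to treat the two cuts. Each of their components shares an invariant open
set with $N$, so has complexity at most two. Let $F'$ be a four-dimensional
component of the $T$-fixed set of either cut.

Suppose that $F'$ is not contained in $N_a$. Then it is a component of
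$F_{\le a}$ or $F_{\ge a}$, for a four-dimensional component $F$ of $N^T$. If
$F_a$ is empty then $F'=F$. Otherwise each component of $F_{\ge a}$ contains
exactly one component of $F_a$, namely its minimum. Every connected symplectic
four-orbifold has $b^+\ge1$, and $b^+(F)=1$. By (\ref{bplus}), every component of
$F_{\le a}$ and $F_{\ge a}$ has $b^+=1$.

Suppose instead that $F'\subset N_a$. The torus $T\times S^1$ acts on
$N_{\ge a}$. Let $T'$ be the subtorus of codimension one which acts trivially on
the normal line to $N_a$ along $F'$. The component $X$ of $(N_{\ge a})^{T'}$
containing $F'$ has dimension six, and $F'$ is the minimum of $\mu$ on $X$. The
maximum is fixed by $T'$ and $S^1$, hence by $T$, and it is disjoint from $N_a$.
If it has dimension four, it is a component of $N^T$ by Lemma \ref{cx}, and so
has $b^+=1$. Now Lemma \ref{six} gives $b^+(F')=1$.
\eproof

\subsection{Removing a global circle action}

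We prove Theorem \ref{main} by induction on the dimension. From now until the end
of Section 4, we assume that all admissible orbifolds of dimension less than
$2n$ are HR.

\begin{propn}\label{circle}
Let $N$ be connected and admissible of dimension $2n$. If $N$ has a non-trivial
Hamiltonian circle action which commutes with $K$, then $N$ is HR.
\end{propn}

\bproof Let $\mu$ be the moment map of the circle; it is $K$-invariant. For
regular values $b<c$, write $N_{[b,c]}$ for the result of cutting at both. Every
regular reduced space $N_t$ is admissible, and so is HR by induction.

Suppose first that all of $[b,c]$ consists of regular values. Let $t\in[b,c]$.
For small $\eps$, the normal form near $\mu^{-1}(t)$ identifies each of
$N_{[t,t+\eps]}$ and $N_{[t-\eps,t]}$ with $(\mu^{-1}(t)\times S^2)/S^1$, with a
class of the form $\beta+\eps\varphi$. By Lemma \ref{thin} both are HR for all
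$\eps$ below a bound depending on $t$. By compactness, $[b,c]$ can be partitioned
into finitely many such intervals. So $N_{[b,c]}$ is HR by Lemma \ref{glue}.

Now let $a$ be a critical value. Choose $K\times S^1$-equivariant tubular
neighborhoods of the fixed components at level $a$. In them
$$ \mu=a+\sum w_j|v_j|^2/2,\qquad r=\sum|v_j|^2/2, $$
with non-zero weights $w_j$. Fix $\rho>0$ smaller than all the $|w_j|$. For small
$\delta$, let $W=N_{[a-\rho\delta,\,a+\rho\delta]}$. At a point with $r=\delta$
where the flows of $\mu$ and $r$ are dependent, $v$ lies in a single weight
space, and so $|\mu-a|>\rho\delta$. Hence $\delta$ is a regular value of $r$ on
$W$, and we can cut $W$ there. The reduced space is HR by induction.

The piece $r\ge\delta$ is $N'_{[a-\rho\delta,\,a+\rho\delta]}$, where $N'$ is the
blow-up of $N$ of size $\delta$ along the fixed components at level $a$. The
orbifold $N'$ is admissible. Its new fixed points lie at the levels
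$a+w_j\delta$, so it has none in this interval. This piece is therefore HR by the
first case, applied to $N'$.

The piece $r\le\delta$ is a union of bundles $(P\times Q)/G$, one for each fixed
component $F$ at level $a$. Here $G$ is the product of the unitary groups of the
weight spaces, $P\to F$ is the frame bundle, and $Q$ is the toric orbifold cut
out of the normal space by
$$ r\le1,\qquad \Big|\sum w_j|v_j|^2/2\Big|\le\rho. $$
The symplectic class is $\beta+\delta\varphi$. The base $F$ is HR by induction,
and $Q$ is K\"ahler with cohomology of type $(p,p)$ \cite{LT}. By Lemma
\ref{thin} this piece is HR for small $\delta$. Thus $W$ is HR by Lemma
\ref{glue}.

Finally, $N$ can be cut into finitely many pieces of the two kinds just
considered, and Lemma \ref{glue} applies again.
\eproof

\section{Surgery along the Thimm actions}

If $K$ is a torus, Proposition \ref{circle} completes the induction, since an
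admissible orbifold with trivial action is HR by definition. In general there may
be no global circle action commuting with $K$, and we use the local ones of
\cite{W1} instead.

\subsection{Cutting by a polytope}

Let $N$ be connected and admissible of dimension $2n$. Let $\tPhi:N\to\ft_+^*$ be
the composition of $\Phi$ with the quotient map to the positive chamber, and let
$\Delta=\tPhi(N)$.

We recall the following consequence of the cross-section theorem, due to Thimm
and Guillemin--Sternberg; see \cite[Section 3.2]{W1}. Let $\xi\in\ft$ be
rational. Then $\langle\tPhi,\xi\rangle$ is smooth on the open set where $\tPhi$
avoids the walls of all simple roots $\alpha$ with $\alpha(\xi)\ne0$. On this set
a multiple of it generates a circle action which commutes with $K$. Over
$\ft^*_+$ its flow is the action of $\exp(t\xi)$. These flows commute with each
other and preserve every $K$-orbit.

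Let $R$ be the set of simple roots whose walls meet $\Delta$. We make a second
induction, and assume that connected admissible orbifolds of dimension $2n$ which
meet fewer walls than $N$ are HR.

Let $L\supset T$ be the connected subgroup with simple roots $R$, and let $S$ be
the identity component of its center. The cross-section $Y=\Phi^{-1}(L\Delta)$ is
a compact connected Hamiltonian $L$-orbifold, and $N=K\times_LY$. For rational
$\xi\in\fs$, the flow above is defined on all of $N$. If one of these flows is
non-trivial, $N$ is HR by Proposition \ref{circle}.

We may therefore assume that $S$ acts trivially on $Y$. The $\fs^*$-component of
$\Phi|_Y$ is then a constant $\lam_0$, and
$$ \Psi=\Phi|_Y-\lam_0 $$
is the moment map for the semisimple group $\bar L=L/S$. Let $\mathcal C$ be the
positive chamber of $\bar L$. Let $\varpi_\alpha$, $\alpha\in R$, be the basis of
$\ft\cap[\fl,\fl]$ dual to $R$, and put
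$\mu_\alpha=\langle\tPhi,\varpi_\alpha\rangle$. For $\lam$ in the interior of
$\mathcal C$, define
$$ \Pi_\lam=\{x\in\mathcal C\ |\ \langle x,\varpi_\alpha\rangle\le
\langle\lam,\varpi_\alpha\rangle \mbox{ for all }\alpha\in R\}. $$
If equality holds for $\alpha$, then $\lam-x$ is a non-negative combination of
the other roots in $R$, and so
$\langle x,\alpha^\vee\rangle\ge\langle\lam,\alpha^\vee\rangle>0$. Thus the facet
of $\Pi_\lam$ labelled by $\alpha$ misses the wall of $\alpha$, and $\mu_\alpha$
has a periodic flow near the preimage of that facet.

We can cut along all the facets at once, provided that at each point the flows
of the facets through it are independent \cite{W2,M}. If they are dependent at
$y\in\Psi^{-1}(\Pi_\lam)$, then $y$ is fixed by a non-zero $\xi$ in the span of
the corresponding $\varpi_\alpha$, and
$\langle\lam,\xi\rangle=\langle\Psi(y),\xi\rangle$. There are finitely many
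stabilizer algebras for $T$, and the moment map of each is locally constant on
its fixed set. So this happens only for $\lam$ in a finite union of affine
hyperplanes. We call the other $\lam$ {\em generic}. For generic $\lam$ the cut
$$ N_\lam=K\times_LY_\lam $$
is a connected or empty Hamiltonian $K$-orbifold, with polytope
$\Delta\cap(\lam_0+\Pi_\lam)$.

\begin{lemma}\label{shrink}
For generic $\lam$ the orbifold $N_\lam$ is admissible. If it is HR, then so is
$N$.
\end{lemma}

\bproof The weight $\lam$ is a positive combination of the roots in $R$. We can
therefore follow the ray through $\lam$ by a staircase
$\lam=\lam^0,\lam^1,\dots,\lam^s$ in the interior of $\mathcal C$, each step
being a positive multiple of one root in $R$. We choose the lengths of the steps
so that every $\lam^i$ is generic, and go far enough that $N_{\lam^s}=N$.

Suppose that $\lam^{i+1}=\lam^i+t\alpha$, and let
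$a=\langle\lam^i,\varpi_\alpha\rangle$. Every point of $\Pi_{\lam^{i+1}}$ with
$\langle x,\varpi_\alpha\rangle\ge a$ lies on the $\alpha$-facet of
$\Pi_{\lam^i+t'\alpha}$ for some $t'\in[0,t]$, and so is off the wall of
$\alpha$. Hence a multiple of $\mu_\alpha$ is a cutting function on
$N_{\lam^{i+1}}$, and the lower piece is $N_{\lam^i}$. By Lemma \ref{adm} and
descending induction on $i$, all the pieces are admissible. The upper piece meets
fewer walls than $N$, and the reduced space has smaller dimension, so both are
HR. By Lemma \ref{glue}, if $N_{\lam^i}$ is HR then so is $N_{\lam^{i+1}}$.
\eproof

Let $Z=\Psi^{-1}(0)$. If $Z$ is empty, then so is $N_\lam$ for small $\lam$, and
we are done. Otherwise $Z$ is connected. Let $d$ be the largest dimension of a
stabilizer in $\bar L$ of a point of $Z$. Our third and last induction is on $d$,
the empty case serving as $d=-1$.

\subsection{Blowing up the zero level}

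Let $Z_d\subset Z$ be the closed set where the stabilizer has dimension $d$. Let
$z\in Z_d$ have stabilizer $H_z$, with Lie algebra $\fh$. Near the orbit of $z$
the normal form is
$$ \bar L\times_{H_z}(\fh^0\times V_z),\qquad
\Psi[k,\zeta,v]=k(\zeta+\Psi_{V_z}(v)), $$
where $\fh^0$ is the annihilator of $\fh$, and where in the orbifold case $H_z$
is replaced by a finite extension. In this model $Z_d$ is given by $\zeta=0$ and
$v\in V_z^\fh$. So $Z_d$ is a compact suborbifold.

Choose an invariant compatible almost complex structure $J$ on $Y$. The spaces
$J(\fl z)$ form a bundle over $Z_d$ on which $d\Psi$ is injective, while $d\Psi$
vanishes on $TZ_d$. Let $C$ be the image of a small disk bundle in this bundle
under the exponential map. It is an invariant suborbifold, and its tangent space
at $z$ is the symplectic subspace
$$ \fl z\oplus J(\fl z)\oplus V_z^\fh. $$
After shrinking, $C$ is symplectic, and $|\Psi(\exp_z u)|$ is bounded below by a
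constant multiple of $|u|$. Therefore $C$ is closed in the preimage under $\Psi$
of a small ball. For small generic $\lam$, its cut $C_\lam$ is a compact
invariant symplectic suborbifold of $Y_\lam$.

\begin{lemma}\label{blow}
If $V_z^\fh\ne V_z$ for all $z\in Z_d$, then $N$ is HR.
\end{lemma}

\bproof In this case $C_\lam$ has positive codimension. Let $r=|v|^2/2$ on an
equivariant tubular neighborhood of $C_\lam$ in $Y_\lam$. Extend $r$ by
$K$-invariance, and cut $N_\lam$ at $r=\delta$ for small $\delta$. The piece
$r\le\delta$ is HR by Proposition \ref{circle}, and the reduced space is HR by
induction. By Lemmas \ref{glue} and \ref{shrink}, it remains to show that the
other piece $N'=K\times_LY'$ is HR, where $Y'$ is the blow-up of $Y_\lam$.

The polytope of $N'$ lies in $\Delta$. So either $N'$ meets fewer walls than $N$,
or it has the same $L$ and $\lam_0$. It is therefore enough to show that the
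stabilizers on the zero level of $\Psi$ in $Y'$ have dimension less than $d$.
Away from the exceptional divisor this is clear, because $Z_d\subset C$.

Suppose that a point $[v]$ of the exceptional divisor has $\Psi(v)=0$ and is
fixed by a subalgebra $\fh$ of dimension $d$. Here $r(v)=\delta$, and $v$ is a
normal vector at some $c\in C_\lam$. Since $\delta$ is small, $\Psi(c)$ is small,
so $c$ lies in the uncut part of $C_\lam$ and we can write $c=\exp_z u$. The
algebra $\fh$ fixes $c$, and hence fixes $z$ and $u$. It therefore fixes the
geodesic from $z$ to $c$, and so $\langle\Psi(c),\xi\rangle=0$ for $\xi\in\fh$.
Each $\xi\in\fh$ acts on the complex line through $v$ as a multiple $\chi(\xi)$
of the scalar rotation. Thus
$$ 0=\langle\Psi(v),\xi\rangle=\langle\Psi(c),\xi\rangle+\chi(\xi)\delta
=\chi(\xi)\delta. $$
So $\fh$ fixes $v$, and $v\in Z_d\subset C$. This contradicts $r(v)=\delta$.
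\eproof

\subsection{The last piece}

The points $z\in Z_d$ with $V_z^\fh=V_z$ form a union of components of $Z_d$,
and by the normal form this union is open in $Z$. Since $Z$ is connected, the
only case left is that $Z=Z_d$ and $V_z^\fh=V_z$ everywhere.

Then $Z$ is a coisotropic suborbifold, and all of its stabilizer algebras are
conjugate to a single $\fh$. Let $H\subset\bar L$ be the corresponding connected
subgroup. Let $G$ be the quotient by $H$ of the normalizer of $H$, and let
$P\subset Z$ be the set of points with stabilizer algebra $\fh$. The group $G$
acts locally freely on $P$, and
$$ Z=(P\times\bar L/H)/G. $$
The quotient $B=P/G=Z/\bar L$ is symplectic, and by Lemma \ref{cx} its dimension
is at most four.

The space $(P\times T^*(\bar L/H))/G$, with a minimal coupling form, also
contains $Z$ as a coisotropic suborbifold, with the same two-form. By the
coisotropic embedding theorem it is isomorphic to $Y$ near $Z$. Choose a rational
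$\lam$ such that $\eps\lam$ is generic for all small $\eps>0$, and let
$$ Q=(T^*(\bar L/H))_\lam. $$
Rescaling the cotangent fibers identifies the cut of $T^*(\bar L/H)$ at
$\eps\lam$ with $Q$, and multiplies the symplectic form by $\eps$. Hence for
small $\eps$
\begin{equation}\label{last}
N_{\eps\lam}=(K\times P\times Q)/(L\times G),
\end{equation}
with symplectic class $\beta+\eps\varphi$. The base is $K/L\times B$, where $K/L$
is the coadjoint orbit through $\lam_0$.

\begin{lemma}\label{fiber}
$Q$ is HR and has no odd cohomology.
\end{lemma}

\bproof The center of $\bar L$ is a finite subgroup of a connected group, so
dividing $Q$ by it does not change the cohomology. We may therefore assume that
$\bar L$ is adjoint. The $\varpi_\alpha$ are then a basis of the cocharacter
lattice, and so $X=(T^*\bar L)_\lam$ is smooth. It is a multiplicity-free
$\bar L\times\bar L$-manifold. Its polytope is $\{(x,x^*)\ |\ x\in\Pi_\lam\}$,
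where $x^*$ is the dual weight, and its principal isotropy group is that of
$T^*\bar L$.

After scaling, $\lam$ is the highest weight of a representation $E_\lam$ of
$\bar L$. Since $\lam$ is regular, the closure of $\bar L_\C$ in
${\mathbb P}({\rm End}\,E_\lam)$ is the smooth compactification of De Concini and
Procesi \cite{DP}, which has the same polytope and principal isotropy group. By
Knop's theorem \cite{Kn}, these two invariants determine a compact connected
multiplicity-free manifold. So $X$ is this projective variety.\footnote{This
description of the cut of $T^*\bar L$ is not new; see \cite{MT} for a more
general statement.}

Cutting commutes with reduction. Hence $Q$ is the reduction of $X$ by the right
action of $H$, which is locally free on the zero level because $\lam$ is generic.
So $Q$ is a K\"ahler orbifold. A maximal torus of $\bar L\times\bar L$ has
finitely many fixed points on $X$, and $H$ is connected, so $H^*_H(X)$ is of type
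$(p,p)$. The map $H^*_H(X)\to H^*(Q)$ is onto and preserves Hodge types
\cite[Sections 5 and 14]{Ki1}. The lemma follows.
\eproof

We now apply Lemma \ref{thin} to (\ref{last}). With $\Gamma=G/G^0$ and
$\tilde B=P/G^0$, we must check that
\begin{equation}\label{limit}
\big(A(K/L)\otimes A(\tilde B)\otimes A(Q)\big)^\Gamma
\end{equation}
is positive. The first and third factors are positive. If $\dim B\le2$ then so is
the second, and there is nothing more to prove.

Suppose that $\dim B=4$. The module $A(\tilde B)$ is the orthogonal sum of the
positive submodule generated by $A^0(\tilde B)$ and the primitive part $W$ of
$H^2(\tilde B)$. Split $W$ orthogonally as $W_+\oplus W_-$, where the summands
are $\Gamma$-invariant and are positive and negative definite respectively. The
only summand of $A(\tilde B)$ which is not a positive module is $W_+$. So it is
enough to show that $(W_+\otimes A(Q))^\Gamma=0$.

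The $T$-fixed set of $Y_{\eps\lam}$ is $(P\times Q^T)/G$, and it is a union of
components of the $T$-fixed set of the admissible orbifold $N_{\eps\lam}$. By
Lemma \ref{cx}, $Q^T$ is finite. The fixed set is therefore
$(\tilde B\times Q^T)/\Gamma$, and its components have $b^+=1$. Its primitive
second cohomology $(W\otimes H^0(Q^T))^\Gamma$ is thus negative definite, which
means that
$$ (W_+\otimes H^0(Q^T))^\Gamma=0. $$
The actions of $G$ and $T$ on $Q$ commute. By the localization theorem,
$H^0(Q^T)$ and $A(Q)$ are isomorphic as ungraded representations of $\Gamma$. So
(\ref{limit}) is positive, and $N_{\eps\lam}$ is HR for small $\eps$. By Lemma
\ref{shrink}, $N$ is HR. This completes the three inductions and the proof of
Theorem \ref{main}.
\eproof

\section{Which Hamiltonian actions are hard Lefschetz?}

In complexity at most one there are no four-dimensional fixed components, and so
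Theorem \ref{main} holds with no condition on the fixed set.

In complexity two the condition on $b^+$ cannot be dropped. Let $\omega_1$ and
$\omega_2$ be two forms of a hyperk\"ahler triple on a K3 surface, with
$[\omega_2]$ integral. There is a two-sphere bundle over the K3 surface with a
Hamiltonian circle action whose reduced forms are $\omega_1+t\omega_2$, for
$-1\le t\le1$. As in Cho's examples \cite{C1}, multiplication by the symplectic
class has a kernel on $H^2$, because the classes at the two ends are orthogonal.
Products with toric manifolds give such examples in all higher dimensions.

For Karshon's question the circle need not be a subgroup of $K$, or even commute
with it.

\begin{lemma}
Let $M$ be a compact connected Hamiltonian $K$-manifold of complexity at most
two. If $M$ has any Hamiltonian circle action with isolated fixed points, then
the action of $K$ is admissible.
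\end{lemma}

\bproof For a symplectic manifold $F$ put
$\kappa(F)=\chi_y(F)-\sum_kb_{2k}(F)(-y)^k$, where $\chi_y$ is the Hirzebruch
genus. By the localization formula for $\chi_y$ \cite{HT} and Morse theory, every
Hamiltonian circle action on $M$ satisfies
$$ \kappa(M)=\sum_F(-y)^{\nu_F}\kappa(F), $$
where the sum is over the fixed components and $2\nu_F$ is the index. The action
with isolated fixed points shows that $\kappa(M)=0$ and that $M$ has no odd
cohomology.

Now use a circle in $T$ whose fixed set is $M^T$. Its fixed components have no
odd cohomology and have dimension at most four. Points and spheres have
$\kappa=0$. In dimension four, with $b_1=0$, the Todd genus is $(1+b^+)/2$, and
so $\kappa(F)=\frac12(b^+(F)-1)(1+y)^2$. Dividing by $(1+y)^2$ and setting $y=-1$
gives $\sum(b^+(F)-1)=0$, summed over the four-dimensional components. Every term
is non-negative, so every term is zero.
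\eproof

In complexity three the base $B$ of the last piece can have dimension six. There
the Hodge--Riemann relations depend on the symplectic class and not only on the
topology, and we do not know whether isolated fixed points force them. In
particular Karshon's question remains open for a circle acting on an
eight-manifold with no further symmetry.

Since a manifold which has a Hamiltonian circle action with isolated fixed points
has no odd cohomology, Theorem \ref{main} and the last lemma give

\begin{thm}
Let $(M^{2n},\omega)$ be a compact connected symplectic manifold which has a
Hamiltonian circle action with isolated fixed points. Suppose that some compact
connected Lie group has a Hamiltonian action on $M$ of complexity at most two.
Then $M$ is hard Lefschetz, and
$$ (-1)^k\int_M a^2\,[\omega]^{n-2k}>0 $$
for every non-zero primitive class $a\in H^{2k}(M,\R)$ with $2k\le n$. In
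particular
$$ b_0(M)\le b_2(M)\le\dots\le b_{2\lfloor n/2\rfloor}(M). $$
\end{thm}

\end{document}
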